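\documentclass[aip,jmp,preprint]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm,bm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ep}{\epsilon}
\newcommand{\pd}{\partial}
\newcommand{\un}{\underline}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sh}{\mathsf{h}}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title{Nonlinear WKB after wave breaking:\\ shock trains in several space dimensions}
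\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sound wave whose amplitude and wavelength are both of order $\ep$ steepens on a time scale of order one into a train of $O(1/\ep)$ weak shocks. Nonlinear WKB still makes a prediction in this regime, but for systems in more than one space dimension the prediction has lacked a proof. We give one for acoustic modes of conservation laws with a convex entropy, including the compressible Euler equations. Every piecewise smooth entropy solution of the Burgers profile equation with separated shocks is the leading term of a family of exact entropy solutions. These solutions exist on the whole time interval on which the background, the phase and the profile are given. They have asymptotic expansions to all orders, and they persist under polynomially small compatible perturbations of the data. No symmetry, irrotationality or analyticity is assumed. The key step is a spacetime vector potential that turns the linearized Rankine--Hugoniot conditions into transmission conditions within $O(\ep)$ of the identity. As an example, we derive the equations coupling broken sound waves to a mean flow, including the decay of wave action and the generation of mean circulation.
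\end{abstract}

\maketitle

\section{Introduction}

Nonlinear WKB describes a short wave by a profile that depends on the spacetime point $x$ and on an angle $\theta$, which is then set equal to a rapidly varying phase. Consider a system of conservation laws
\begin{equation}\label{cl}
\pd_\mu F^\mu(v)=0 .
\end{equation}
For a wave whose amplitude and wavelength are both of order $\ep$, the method predicts
\begin{equation}\label{ansatz}
v=\un v(x)+\ep\,\sigma\big(x,S(x)/\ep\big)\,r(x)+\cdots .
\end{equation}
Here $\un v$ is a smooth background solution, $S$ solves an eikonal equation, $r$ is a polarization vector, and $\sigma$ solves Burgers' equation along rays.\cite{CB,HK,Whitham}

Burby and Ruiz\cite{BR} showed that, for ideal fluids, the equations governing the profile are variational and conserve wave action and a family of circulation integrals. Applying this to sound in an isothermal fluid, they obtained a conservative model of wave--mean-flow interaction. Their profiles are smooth, and they name harmonic generation as a subject for future work. For sound, harmonic generation ends in wave breaking. The Burgers nonlinearity acts on the time scale of the mean flow and turns $\sigma$ into a sawtooth. The flow \eqref{ansatz} then contains $O(1/\ep)$ curved shock fronts, each of strength $O(\ep)$. In this regime waves change a mean flow irreversibly, as when bores drive currents in the surf zone.\cite{Peregrine,Buhler} This paper asks whether \eqref{ansatz} still describes solutions of \eqref{cl}.

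The difficulty is already visible for the Euler equations. Each front moves at nearly the speed of sound, so it is a nearly characteristic free boundary. A vortex, or a sound wave traveling in another direction, crosses $O(1/\ep)$ fronts in unit time. An estimate that loses a fixed factor $C>1$ at each front gives the bound $C^{1/\ep}$, which no power of $\ep$ can offset. The loss must be $1+O(\ep)$ per front, even for waves at grazing incidence.

Much is known in neighboring regimes. Before breaking, \eqref{ansatz} was justified by Gu\`es\cite{Gues} and by Joly, M\'etivier and Rauch.\cite{JMR} After breaking, it was justified in one space dimension by DiPerna and Majda,\cite{DM} with extensions in Refs.~\onlinecite{Schochet,Cheverry,CXZ}. Scalar laws in several dimensions are treated in Refs.~\onlinecite{CJR,CHJ}. The $L^1$ and $BV$ estimates available in those settings fail for multidimensional systems.\cite{Rauch} For such systems, Majda\cite{Majda} constructed a single shock front. M\'etivier\cite{Metivier} and Francheteau and M\'etivier\cite{FM} treated a single weak front uniformly in its strength, and Williams\cite{Williams} treated oscillations incident on a single strong front. Ginsberg and Rodnianski\cite{GR} proved global stability of a pair of shocks in irrotational flow. We know of no earlier justification of \eqref{ansatz} for a multidimensional system when the periodic profile contains shocks.

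We will prove that \eqref{ansatz} is valid for such shock trains, to all orders and in every dimension (Theorem \ref{main}). The main new idea is to write the linearized perturbation as the spacetime divergence of a vector potential. The freedom in the potential can be used to eliminate the displacement of the fronts. What remains is a symmetric hyperbolic system whose transmission conditions are algebraic and close to the identity.

Section \ref{sec:def} gives the definitions and states the main theorem. Section \ref{sec:wkb} constructs the WKB series. Section \ref{sec:cells} proves an estimate for transmission through many thin cells, and Section \ref{sec:pot} reduces the linearized shock problem to it. Section \ref{sec:exact} constructs the exact solutions, using an iteration given in the Appendix. Section \ref{sec:ex} derives the wave--mean-flow equations. Section \ref{sec:disc} discusses the origins of the method and the limits of the result.

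Throughout, $\TT=\RR/\mathbb Z$, and $\ep$ runs through a sequence of reciprocals of integers tending to zero. Functions are $C^\infty$ up to the boundary of each piece on which they are defined. Constants in $O(\cdot)$ are independent of $\ep$. We write $X\lesssim Y$ if $X\le C\ep^{-M}Y$, where $C$ and $M$ may depend on the number of derivatives involved but not on $\ep$. A family of functions is \emph{negligible} if each of its derivatives is $O(\ep^M)$ for every $M$. A function is \emph{flat} if it vanishes to infinite order at $t=0$.

\section{Shock profiles and shock trains\label{sec:def}}

Let $x=(t,\bm x)\in\Omega=[0,T]\times\TT^d$, and let $v$ range over an open subset of $\RR^n$. We assume that $F^\mu=\pd_v\cP^\mu$ for scalar functions $\cP^\mu$, so that the matrices $A^\mu=\pd_vF^\mu$ are symmetric, and that $A^0>0$. Any system with an entropy whose Hessian is positive definite takes this form in entropy variables. The entropy current is $v\cdot F^\mu-\cP^\mu$. We put $A(\xi)=\xi_\mu A^\mu$, and we underline quantities evaluated on the background.

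\begin{definition}
Let $\un v$ be a smooth solution of \eqref{cl} on $\Omega$. Let $S:\Omega\to\TT$ and $r:\Omega\to\RR^n$ be smooth, with $r\cdot\un A^0r=1$. Put $\kappa=dS$ and $Q=\kappa_\mu\pd_v^2F^\mu(\un v)$. The triple $(\un v,S,r)$ is \emph{acoustic} if the following hold.
\begin{itemize}
\item[(A1)] $\un A(\kappa)$ is negative semidefinite, with kernel $\RR r$.
\item[(A2)] $\Gamma=r\cdot Q(r,r)>0$.
\item[(A3)] $\un A(\xi)r=0$ only if $\xi\in\RR\kappa$.
\item[(A4)] $S(0,\cdot)$ is the last component of a diffeomorphism of $\TT^d$.
\end{itemize}
\end{definition}

Condition (A1) is the eikonal equation for the fastest characteristic speed, which is assumed simple. Condition (A2) is genuine nonlinearity. Condition (A3) says that this speed is strictly convex in directions transverse to the wave vector, as in Ref.~\onlinecite{Metivier}. Condition (A4) only serves to provide global coordinates. Define
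\begin{equation}
\cX=(r\cdot\un A^\mu r)\,\pd_\mu,\qquad \beta=r\cdot\pd_\mu(\un A^\mu r).
\end{equation}
The integral curves of $\cX$ are the rays. We have $\cX t=1$, $\cX S=0$, and $r\cdot\pd_\mu(\un A^\mu ra)=(\cX+\beta)a$ for every scalar $a$.

\begin{definition}
Let $m\ge1$, and let $\Theta_j:\Omega\to\RR$, $j\in\mathbb Z$, satisfy $\Theta_j<\Theta_{j+1}$ and $\Theta_{j+m}=\Theta_j+1$. A \emph{profile} is a function of $(x,\theta)$ that is $1$-periodic in $\theta$ and smooth on each $D_j=\{\Theta_j\le\theta\le\Theta_{j+1}\}$. Its $\theta$-average is $\langle\cdot\rangle$. Its jump $[\cdot]_j$ at $\Theta_j$ is the limit from above minus the limit from below. A \emph{shock profile} is a scalar profile $\sigma$, with $\langle\sigma\rangle=0$ and $[\sigma]_j<0$ for all $j$, that is a weak solution of
\begin{equation}\label{burgers}
\cX\sigma+\beta\sigma+\pd_\theta(\Gamma\sigma^2/2)=0 .
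\end{equation}
\end{definition}

\begin{remark}\label{saw}
Shock profiles exist on all of $[0,T]$, however large $T$ is. The sawtooth $\sigma=\mathsf a(x)(\theta-\frac12)$, $0<\theta<1$, is a shock profile if $\mathsf a>0$ and $\cX(1/\mathsf a)=\beta/\mathsf a+\Gamma$. This linear equation for $1/\mathsf a$ preserves positivity, so $\mathsf a(0,\cdot)$ may be any positive function.
\end{remark}

By (A4) there are coordinates $(y,S)\in\TT^{d-1}\times\TT$ at $t=0$. Extending $y$ by $\cX y=0$ gives global \emph{ray coordinates} $(t,y,s)$ with $s=S$. The index $\alpha\in\{0,\dots,d-1\}$ will refer to $(t,y)$, and the index $d$ to $s$. After multiplication by the positive Jacobian, \eqref{cl} becomes a conservation law in these coordinates. Its fluxes, again written $F^\mu$, now depend on $(t,y,s)$ as well as on $v$. The matrices $A^\mu$ remain symmetric with $A^0>0$, and (A1)--(A3) hold with $\kappa=ds$. In particular,
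\begin{equation}\label{indep}
\un A^0r,\ \dots,\ \un A^{d-1}r\quad\text{are linearly independent.}
\end{equation}

\begin{definition}
A \emph{train} $\su=(v,\varphi)$ with $L=m/\ep$ fronts consists of functions $\varphi_j(t,y)$ and $v_j(t,y,z)$, $j\in\mathbb Z$, with
\[
\varphi_j<\varphi_{j+1},\qquad \varphi_{j+L}=\varphi_j+1,\qquad v_{j+L}=v_j .
\]
Each $v_j$ is defined on the \emph{cell} $[0,T]\times\TT^{d-1}\times[0,\ep]$. The train represents the piecewise smooth field on $\Omega$ that equals $v_j(t,y,z)$ at
\begin{equation}
s=\Phi(t,y,z)=\varphi_j+(z/\ep)(\varphi_{j+1}-\varphi_j).
\end{equation}
At the $j$th front we write $G_+=G_j|_{z=0}$, $G_-=G_{j-1}|_{z=\ep}$ and $[G]=G_+-G_-$. The largest $C^k$ norm over $1\le j\le L$ is denoted $|\cdot|_k$. With $F^\mu$ evaluated at $(t,y,\Phi,v)$ and $\Phi_\mu=\pd_\mu\Phi$, put
\begin{equation}
\cF^\alpha=\Phi_zF^\alpha,\qquad \cF^z=F^d-\Phi_\alpha F^\alpha,\qquad \cA^\mu=\pd_v\cF^\mu .
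\end{equation}
On cells, $\mu$ and $\nu$ run over the values of $\alpha$ and over $z$. The \emph{residual} of the train is
\begin{equation}
\cN(\su)=(E,J)=\big(\pd_\mu\cF^\mu,\ [\cF^z]\big).
\end{equation}
The train is \emph{exact} if $\cN(\su)=0$. Initial data are \emph{compatible} if they are attained by a train, defined for a short time, whose residual is flat.
\end{definition}

The equation $E=0$ is \eqref{cl} between the fronts, and $J=0$ is the Rankine--Hugoniot condition. Exact trains are therefore weak solutions. Compatibility is the usual necessary condition for the solution to stay smooth between the given fronts.

\begin{theorem}[Validity of nonlinear WKB for shock trains]\label{main}
Let $(\un v,S,r)$ be acoustic on $[0,T]\times\TT^d$, and let $\sigma$ be a shock profile. There are profiles $v^{(k)}$, functions $\eta^{(k)}_j$, and trains $\su^\ep_{\rm WKB}$ whose states and fronts are asymptotic sums of
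\begin{equation}\label{series}
v\sim\un v+\ep\,\sigma(x,S/\ep)\,r+\sum_{k\ge2}\ep^kv^{(k)}(x,S/\ep),
\qquad
S/\ep\sim\Theta_j+\sum_{k\ge2}\ep^{k-1}\eta_j^{(k)},
\end{equation}
with the following properties.
\begin{itemize}
\item[(a)] For all small $\ep$ there is an exact train $\su^\ep$ on $[0,T]$ such that $\su^\ep-\su^\ep_{\rm WKB}$ is negligible. Its $m/\ep$ fronts are Lax shocks and satisfy the entropy inequality. The corresponding weak solution $v^\ep$ obeys
\begin{equation}\label{Lp}
\sup_{0\le t\le T}\big\|v^\ep-\un v-\ep\,\sigma(x,S/\ep)\,r\big\|_{L^p(\TT^d)}=O(\ep^{1+1/p}),\qquad 1\le p<\infty .
\end{equation}
\item[(b)] For every $k$ there is a $k'$ such that the following holds for $\ep\le1/k'$. Any compatible data within $\ep^{k'}$ of $\su^\ep_{\rm WKB}|_{t=0}$ in $C^{k'}$ are attained by an exact train $\su$ on $[0,T]$ with $|\su-\su^\ep_{\rm WKB}|_k\le\ep^k$.
\end{itemize}
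\end{theorem}

\section{The nonlinear WKB extension with shocks\label{sec:wkb}}

We first solve the equations for the profile to all orders in $\ep$, working in the original coordinates. For profiles $P^\mu$ and $H$, define a pair consisting of an interior part and a jump part by
\[
\Div(P^\mu,H)=\big(\pd_\mu P^\mu+\pd_\theta H\ ;\ [H-\pd_\mu\Theta_j\,P^\mu]_j\big).
\]
The \emph{mean} of such a pair is $\langle f;g\rangle=\langle f\rangle+\sum_{j=1}^mg_j$. Leibniz's rule gives
\begin{equation}\label{mean}
\langle\Div(P^\mu,H)\rangle=\pd_\mu\langle P^\mu\rangle .
\end{equation}
A pair with zero mean equals $\Div(0,H)$, where $H$ is found by integrating in $\theta$. If the pair is orthogonal to $r$, then $H$ may be taken orthogonal to $r$, and so in the range of $\un A(\kappa)$. Thus
\begin{equation}\label{solv}
\langle f;g\rangle=0,\quad r\cdot(f;g)=0
\quad\Longrightarrow\quad
(f;g)=\Div(0,\un A(\kappa)b)\ \text{ for some profile } b .
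\end{equation}

Let $U$ be a profile with jumps at $\theta=\Theta_j^\ep$. The field $U(x,S/\ep)$ is a weak solution if the pair
\begin{equation}\label{ext}
\mathcal R=\Div\big(F^\mu(U),\ \ep^{-1}\kappa_\mu F^\mu(U)\big),
\end{equation}
formed with $\Theta^\ep_j$ in place of $\Theta_j$, vanishes. This is the nonlinear WKB extension of Ref.~\onlinecite{BR} with jump conditions added. We extend each piece of each profile smoothly beyond $D_j$, so that it can be evaluated up to $\Theta^\ep_j$ and $\Theta^\ep_{j+1}$. Formal expansions in $\ep$ on $D_j$ do not depend on these extensions.

\begin{proposition}\label{formal}
There are formal series $U=\un v+\ep\sigma r+\sum_{k\ge2}\ep^kv^{(k)}$ and $\Theta^\ep_j=\Theta_j+\sum_{k\ge2}\ep^{k-1}\eta_j^{(k)}$ for which $\mathcal R$ vanishes to all orders.
\end{proposition}

\begin{proof}
Start with $U=\un v+\ep\sigma r+\ep^2b$ and $\Theta_j^\ep=\Theta_j$. By (A1),
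\[
\mathcal R=\ep\Div\big(\un A^\mu r\sigma,\ \un A(\kappa)b+\tfrac12\sigma^2Q(r,r)\big)+O(\ep^2).
\]
The coefficient of $\ep$ is orthogonal to $r$ by \eqref{burgers}, and it has zero mean because $\langle\sigma\rangle=0$. By \eqref{solv} we can choose $b$ so that it vanishes.

Now suppose that $\mathcal R=\ep^k(f;g)+O(\ep^{k+1})$ with $k\ge2$. Add $\ep^k(W+ar)+\ep^{k+1}b$ to $U$, and add $\ep^{k-1}\eta_j$ to $\Theta_j^\ep$. Here $a$ and $b$ are profiles, while $W$ and $\eta_j$ depend only on $x$. Lower orders are unaffected because $\un A(\kappa)r=0$. Terms nonlinear in the corrections are $O(\ep^{2k-1})$. The coefficient of $\ep^k$ becomes
\begin{equation}\label{step}
(f;g)+\Div\big(\un A^\mu(W+ar),\ \un A(\kappa)b+\sigma Q(r,W+ar)\big)
-\big(0\,;\ \pd_\mu(\eta_j[\sigma]_j\un A^\mu r)\big).
\end{equation}
To obtain the last term, let $\ep\Delta_1^\mu+\ep^2\Delta_2^\mu+\cdots$ be the difference of the fluxes of the two pieces that meet at $\Theta_j$. The jump part of $\mathcal R$ at order $\ep$ is $\kappa_\mu\Delta^\mu_2-\pd_\mu\Theta_j\Delta_1^\mu$. Its variation with respect to $\Theta_j$ in the direction $\eta$ is
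\[
\eta\,\pd_\theta(\kappa_\mu\Delta_2^\mu)-\eta\,\pd_\mu\Theta_j\,\pd_\theta\Delta_1^\mu-\pd_\mu\eta\,\Delta_1^\mu .
\]
The interior equation at order $\ep$ gives $\pd_\theta(\kappa_\mu\Delta_2^\mu)=-\pd_\mu\Delta_1^\mu$ at $\theta=\Theta_j$. The variation therefore equals $-\pd_\mu\big(\eta\,\Delta_1^\mu(x,\Theta_j(x))\big)$, which is the term in \eqref{step}.

We make \eqref{step} vanish in four steps, with zero initial data in the first three.

(1) Solve the symmetric hyperbolic system $\pd_\mu(\un A^\mu W)=-\langle f;g\rangle$.

(2) The $r$-component of the interior part vanishes if $(\cX+\beta)a+\pd_\theta(\Gamma\sigma a)$ equals a known profile. By the jump condition for \eqref{burgers}, $\Gamma\sigma-\cX\Theta_j$ equals $\Gamma[\sigma]_j/2<0$ just above $\Theta_j$, and $-\Gamma[\sigma]_j/2>0$ just below it. Hence $\cX+\Gamma\sigma\pd_\theta$ points strictly out of $D_j$ on both sides. Backward characteristics stay in $D_j$ until $t=0$, and they define a smooth solution $a$.

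(3) The $r$-component of the jump part vanishes if $(\cX+\beta)(\eta_j[\sigma]_j)$ equals a known function. Since $[\sigma]_j\ne0$, this determines $\eta_j$.

(4) The pair \eqref{step} is now orthogonal to $r$. By \eqref{mean} and step (1), its mean is $\pd_\mu(\un A^\mu r\,\bar a)$, where $\bar a=\langle a\rangle-\sum_{j=1}^m\eta_j[\sigma]_j$. Taking the $r$-component gives $(\cX+\beta)\bar a=0$, so $\bar a=0$. Now choose $b$ by \eqref{solv}.
\end{proof}

The stability analysis uses only the following features of this construction.

\begin{definition}
A family of trains is \emph{regular} if, uniformly in $\ep$ and $j$:
\begin{itemize}
\item[(R1)] $v=\un v(t,y,\Phi)+\ep\hat v$, where $\hat v$, $\pd_\alpha\hat v$ and $\ep\pd_z\hat v$ are $O(1)$;
\item[(R2)] $\Phi_z$, $1/\Phi_z$ and $\pd_\alpha\Phi_z$ are $O(1)$, while $\Phi_\alpha$ and $\pd_{\alpha'}\Phi_\alpha$ are $O(\ep)$;
\item[(R3)] $J=O(\ep^3)$ and $[v]=-\ep\varsigma\,\un e+O(\ep^2)$, where $\un e=r/|r|$ and $\varsigma=-\un e\cdot[v]/\ep$ is bounded below by a positive constant.
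\end{itemize}
It is \emph{approximate} if it is regular, $|\su|_k\lesssim1$ for all $k$, and $\cN(\su)$ is negligible.
\end{definition}

\begin{lemma}\label{wkbtrain}
The series of Proposition \ref{formal} define an approximate family $\su^\ep_{\rm WKB}$.
\end{lemma}

\begin{proof}
By Borel's lemma, the series for $\Theta_j^\ep$ and for each piece $U_j$ are the Taylor series of functions smooth in $(x,\theta,\ep)$. The jump part of $\mathcal R$ is then negligible. The interior part vanishes to infinite order on $D_j\times\{\ep=0\}$, so it is negligible within distance $O(\ep)$ of $D_j$.

In ray coordinates, let $s=\varphi_j(t,y)$ be the solution of $s=\ep\Theta_j^\ep(t,y,s)$, and put $v_j=U_j(t,y,\Phi,\Phi/\ep)$. All derivatives of $\varphi_j$ are $O(\ep)$, and $\Phi_z=\Theta_{j+1}-\Theta_j+O(\ep)$. This gives (R1) and (R2). The residuals $E$ and $J$ are the two parts of $\mathcal R$ multiplied by Jacobian factors, and each derivative costs at most a power of $\ep$. They are therefore negligible. Finally $[v]=\ep[\sigma]_jr+O(\ep^2)$, which gives (R3).
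\end{proof}

\section{A basic theorem on transmission through thin cells\label{sec:cells}}

Consider a linear problem for vector-valued unknowns $V_j=(a_j,b_j)$ on the cells, with $V_{j+L}=V_j$:
\begin{gather}
\cL V+DV=G,\qquad \cL=B^\mu\pd_\mu,\label{model}\\
b_-=b_++\ep\,\cB(a_+,a_-,b_+)+g .\label{trans}
\end{gather}
Here $\cB$ is a linear map depending on $(t,y)$ and $j$. We assume the following for some $c>0$ independent of $\ep$.
\begin{itemize}
\item The $B^\mu$ are symmetric, $B^0\ge c$, and $B^z=\mathrm{diag}(\ep\ell I,\Lambda)$ with $\ell$ scalar.
\item $\Lambda\le-c$, $\ell_+\le-c$ and $\ell_-\ge c$.
\item $B^\mu$, $\pd_\nu B^\mu$, $D$, $\cB$, $\ell$, $\pd_\alpha\ell$, $\ep\pd_z\ell$ and $[\Lambda]/\ep$ are $O(1)$.
\item The coefficients $\mathsf c=(B^\mu,D,\cB)$ satisfy $|\mathsf c|_1\lesssim1$.
\end{itemize}
Thus $a$ is absorbed by each front from both sides, while $b$ passes through the fronts almost unchanged.

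\begin{theorem}[Transmission estimate]\label{cells}
For small $\ep$ and flat $(G,g)$, the problem \eqref{model}--\eqref{trans} has a unique smooth flat solution. For every $k$,
\begin{equation}\label{tameV}
|V|_k\lesssim|(G,g)|_{k+d+2}+|\mathsf c|_{k+d+2}\,|(G,g)|_0 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Energy estimate.} Multiply \eqref{model} by $2e^{-2\gamma t-Kz}V$ and integrate over the cells. Each front contributes the integral of $e^{-2\gamma t}\mathcal Q$ to the left side, where
\[
\mathcal Q=e^{-K\ep}\big(\ep\ell_-|a_-|^2+b_-\cdot\Lambda_-b_-\big)-\ep\ell_+|a_+|^2-b_+\cdot\Lambda_+b_+ .
\]
By \eqref{trans}, $[\Lambda]=O(\ep)$ and Young's inequality, there is a constant $C_1$ such that
\[
-b_-\cdot\Lambda_-b_-\le-(1+C_1\ep)\,b_+\cdot\Lambda_+b_++\frac{c\ep}4\big(|a_+|^2+|a_-|^2\big)+\frac{C_1}\ep|g|^2 .
\]
Take $K=C_1+2$. For small $\ep$ we have $1-e^{-K\ep}(1+C_1\ep)\ge\ep$, and so
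\begin{equation}\label{diss}
\mathcal Q\ge\frac{c\ep}4\big(|a_+|^2+|a_-|^2+|b_+|^2\big)-\frac{C_1}\ep|g|^2 .
\end{equation}
The interior terms coming from $K$, $D$ and $\pd_\mu B^\mu$ are $O(|V|^2)$. Let $\|\cdot\|$ and $\|\cdot\|_\pd$ be the $L^2(e^{-2\gamma t})$ norms over all cells and over all fronts. For $\gamma\ge\gamma_0$ we obtain
\begin{equation}\label{energy}
\gamma\|V\|^2+\ep\|V_\pm\|_\pd^2\le C\big(\gamma^{-1}\|G\|^2+\ep^{-1}\|g\|_\pd^2\big),
\end{equation}
with $C$ and $\gamma_0$ independent of $\ep$.

\emph{Existence.} Fix $\ep$, take $2L$ consecutive cells, and reflect every other one in $z$. With the weight $e^{-Kz}$, the problem becomes a single symmetric hyperbolic system on one cell, with noncharacteristic boundary and local boundary conditions. The form $\mathcal Q$ has exactly $\dim b$ negative directions. Condition \eqref{trans} with $g=0$ defines a subspace of codimension $\dim b$, on which $\mathcal Q$ is positive definite by \eqref{diss}. The boundary conditions are thus maximal and strictly dissipative. Such a problem has a unique smooth flat solution for smooth flat data.\cite{RM} By uniqueness, the solution has period $L$ in $j$.

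\emph{Conormal derivatives.} Let $Z_\alpha=\pd_\alpha$ and $Z_d=h\,\pd_z$, where $h=z(\ep-z)/\ep$. These fields commute with each other. Since $\ep\pd_z\ell=O(1)$, we have $|\ell|\ge c/2$ within a distance of order $\ep$ from either face. Hence $\ep\le C(\ep|\ell|+h)$ on the whole cell. For any $W=(a,b)$ this gives the pointwise bound
\begin{equation}\label{normal}
\ep|\pd_za|+|\pd_zb|\le C\big(|B^z\pd_zW|+|Z_dW|\big)\le C\Big(|\cL W|+\sum_i|Z_iW|\Big).
\end{equation}
Now
\[
Z_i\cL-\cL Z_i=(Z_iB^\mu)\pd_\mu-\delta_{id}\,h'B^z\pd_z .
\]
The coefficient of $\pd_z$ here is block diagonal, with blocks $O(\ep)$ and $O(1)$. By \eqref{normal},
\begin{equation}\label{comm}
|(Z_i\cL-\cL Z_i)W|\le C\Big(|\cL W|+\sum_{i'}|Z_{i'}W|\Big).
\end{equation}

Let $I$ be a multi-index of length $k\ge1$. Call a term \emph{lower order} if it is a derivative of $G$ of order at most $k$, or if it contains at most $k-1$ derivatives of $V$. Up to lower-order terms, $(\cL+D)Z^IV$ is a sum of $k$ commutators of the type \eqref{comm}, each applied to some $W=Z^{I'}V$ with $|I'|=k-1$. For such $W$, the quantity $\cL W$ is itself lower order, by \eqref{model}. Therefore
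\[
|(\cL+D)Z^IV|\le C_k\sum_{|I''|=k}|Z^{I''}V|+\text{lower order},
\]
where $C_k$ is independent of $\ep$. If $Z^I$ contains $Z_d$, the traces of $Z^IV$ vanish. Otherwise $Z^IV$ satisfies \eqref{trans}, with $g$ replaced by $Z^Ig$ plus terms containing at most $k-1$ tangential derivatives of $V_\pm$.

Let $n_k$ be the sum of the $H^k$ norms of $V$ on the cells and of $V_\pm$ on the fronts. Put $c_k=1+|\mathsf c|_{k+1}$ and $d_k=|(G,g)|_k$. In the lower-order terms, a derivative of $V$ of order $i$ has a coefficient $\lesssim c_{k-i}$. Apply \eqref{energy} to each $Z^IV$ and sum. The top-order terms are absorbed by taking $\gamma=\gamma_k$ large, independently of $\ep$. Removing the weight costs the constant $e^{\gamma_kT}$. The $L^2$ norms of all the $Z^IV$ and of their traces are thus $\lesssim d_k+\sum_{i<k}c_{k-i}n_i$.

\emph{Normal derivatives.} Apply \eqref{normal} to $W=\pd_z^iZ^{I'}V$ with $i+|I'|=k-1$. Again $\cL W$ is lower order, and so are the commutators of $Z_d$ with $\pd_z$. Each application trades one $\pd_z$ for one conormal derivative at the cost of a factor $1/\ep$. Induction on $i$ gives
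\[
n_k\lesssim d_k+\sum_{i<k}c_{k-i}\,n_i .
\]
By rescaling $z$, the constants in the Sobolev and interpolation inequalities on the cell are $\lesssim1$. Since $c_0\lesssim1$, interpolation gives $c_ic_{i'}\lesssim c_{i+i'}$ and $c_{k-i}d_i\lesssim d_k+c_kd_0$. Induction on $k$ now yields $n_k\lesssim d_k+c_kd_0$. The embedding $H^{k+d+1}\subset C^k$ gives \eqref{tameV}.
\end{proof}

\section{A vector potential for the linearized shock problem\label{sec:pot}}

We now reduce the linearization of $\cN$ to the problem of Section \ref{sec:cells}. The first step is to describe the normal matrix $\cA^z$.

\begin{lemma}\label{lax}
For a regular family and small $\ep$, the $\cA^\mu$ and their first derivatives are $O(1)$, and $\cA^z=\un A^d+O(\ep)$. The largest eigenvalue of $\cA^z$ is simple and equals $\ep\ell$, where $\ell$, $\pd_\alpha\ell$ and $\ep\pd_z\ell$ are $O(1)$. For some $c>0$, the other eigenvalues are at most $-c$, and $\ell_+\le-c$, $\ell_-\ge c$. If the trains are exact, their fronts are Lax shocks and satisfy the entropy inequality.
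\end{lemma}

\begin{proof}
The bounds on $\cA^\mu$ follow from (R1), (R2) and $\pd_z\Phi_z=0$. Moreover $\cA^z=\un A^d+\ep Y$, where $Y$, $\pd_\alpha Y$ and $\ep\pd_zY$ are $O(1)$. The largest eigenvalue $\lambda$ is a smooth function of the matrix near $\un A^d$, and $\lambda(\un A^d)=0$ by (A1). Hence
\[
\ell=\int_0^1D\lambda(\un A^d+\tau\ep Y)\,Y\,d\tau ,
\]
which gives the bounds on $\ell$. The bound on the other eigenvalues also follows from (A1).

At a front, $\cF^z$ is the same function of $v$ on both sides. Taylor's formula gives
\[
\cA_\pm^z[v]=J\pm\tfrac12\pd_v^2\cF^z([v],[v])+O(\ep^3).
\]
Take the scalar product with the top eigenvector of $\cA^z_\pm$ and use (R3). This gives $\ell_\pm=\mp\varsigma\Gamma'/2+O(\ep)$, where $\Gamma'=\un e\cdot\pd_v^2F^d(\un e,\un e)$ is positive by (A2). These signs are Lax's inequalities. Finally, if $J=0$, the jump of the normal entropy flux is the error of the trapezoidal rule for $\int\cF^z\cdot dv$ from $v_-$ to $v_+$. It equals $-\ep^3\varsigma^3\Gamma'/12+O(\ep^4)$, which is negative.
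\end{proof}

Next we linearize, using the good unknown of Alinhac.\cite{Alinhac}

\begin{lemma}\label{lin}
Let $(\dot v,\psi)$ be a variation of $(v,\varphi)$, and let $\dot\Phi$ be the induced variation of $\Phi$. Put $\zeta=\dot\Phi/\Phi_z$ and $w=\dot v-\zeta\pd_zv$. Then
\begin{equation}\label{linform}
\dot E=\pd_\mu(\cA^\mu w)+\pd_z(\zeta E),\qquad
\dot J=[\cA^zw]-\pd_\alpha(\psi[F^\alpha])+[\zeta E].
\end{equation}
\end{lemma}

\begin{proof}
In terms of total derivatives on the cell, $E=\Phi_z\pd_\alpha F^\alpha+\pd_zF^d-\Phi_\alpha\pd_zF^\alpha$. The chain rule then gives
\[
\dot\cF^\alpha=\cA^\alpha w+\pd_z(\dot\Phi F^\alpha),\qquad
\dot\cF^z=\cA^zw-\pd_\alpha(\dot\Phi F^\alpha)+\zeta E .
\]
Take the divergence and the jump, and note that $\dot\Phi_\pm=\psi$.
\end{proof}

From now on, $l$ denotes an integer depending only on $d$, which may be increased finitely many times.

\begin{theorem}[Solution of the linearized problem]\label{linear}
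Let $\su$ be a regular family with $|\su|_l\lesssim1$. For small $\ep$ and flat $(f,g)$, the problem
\begin{equation}\label{linprob}
\pd_\mu(\cA^\mu w)=f,\qquad [\cA^zw]-\pd_\alpha(\psi[F^\alpha])=g
\end{equation}
has a smooth flat solution such that, for every $k$,
\begin{equation}\label{tame}
|(w,\psi)|_k\lesssim|(f,g)|_{k+l}+|\su|_{k+l}\,|(f,g)|_l .
\end{equation}
The constants depend on the family only through the constants in the hypotheses.
\end{theorem}

\begin{proof}
\emph{The potential.} Put $\tilde f=\int_0^tf\,dt$ and $\tilde g=\int_0^tg\,dt$. We look for $w$ in the form
\[
w=\pd_\nu V^\nu ,
\]
where each of the $d+1$ components $V^\nu$ is a vector of the same size as $w$. We require
\begin{equation}\label{poteq}
\pd_\mu(\cA^\mu V^\nu)-(\pd_\mu\cA^\nu)V^\mu=\delta^\nu_0\,\tilde f .
\end{equation}
In terms of the antisymmetric tensor $\omega^{\nu\mu}=\cA^\nu V^\mu-\cA^\mu V^\nu$, this equation reads
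\begin{equation}\label{stream}
\cA^\nu w=\pd_\mu\omega^{\nu\mu}+\delta_0^\nu\,\tilde f .
\end{equation}
The divergence of \eqref{stream} is the first equation in \eqref{linprob}. Its $z$-component is $\cA^zw=\pd_\alpha\omega^{z\alpha}$, which contains only derivatives tangent to the fronts. The second equation in \eqref{linprob} therefore follows from the algebraic conditions
\begin{equation}\label{alg}
[\cA^zV^\alpha-\cA^\alpha V^z]-\psi[F^\alpha]=\delta^\alpha_0\,\tilde g,\qquad \alpha=0,\dots,d-1 .
\end{equation}

\emph{The interior equations.} Let $e$ be the unit top eigenvector of $\cA^z$ near $\un e$. We need a matrix $R$, depending smoothly on $e$, whose columns form an orthonormal basis of $e^\perp$. To have one globally, append to the system the decoupled scalar equation $\pd_tv'-\pd_sv'=0$, with $v'=0$ in the background and in the train. This preserves all hypotheses, and the extra component is discarded at the end. If $\iota$ is the new basis vector, then $e\perp\iota$, and the reflection $I-(e-\iota)(e-\iota)^T$ maps $\iota$ to $e$. Its other columns form $R$.

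By Lemma \ref{lax}, the first derivatives of $e$ and $R$ are $O(1)$. The matrix $\Lambda=R^T\cA^zR$ satisfies $\Lambda\le-c$ and $[\Lambda]=O(\ep)$. Write
\begin{equation}\label{split}
V^\alpha=a^\alpha e+Rb^\alpha,\qquad \Phi_zV^z=a^ze+Rb^z .
\end{equation}
The principal part of \eqref{poteq} is the same operator $\cA^\mu\pd_\mu$ on each $V^\nu$. In the unknowns $a=(a^\nu)$ and $b=(b^\nu)$, equation \eqref{poteq} therefore has the form \eqref{model}. Its coefficients satisfy the assumptions of Section \ref{sec:cells}, by Lemma \ref{lax} and (R2).

\emph{The transmission conditions.} At a front, replace $\psi$ by a new scalar unknown $q$ through
\begin{equation}\label{psi}
\psi=\frac{[a^z]-q}{\ep\varsigma}.
\end{equation}
The two traces of each of $e$, $R$, $\Lambda$ and $A^\alpha$ differ from the background value at the front by $O(\ep)$. Using \eqref{split}, $\cA^\alpha=\Phi_zA^\alpha$ and (R3), we find
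\begin{align*}
[\cA^zV^\alpha]&=\un R\,\un\Lambda\,[b^\alpha]+O(\ep)V_\pm,\\
[\cA^\alpha V^z]&=\un A^\alpha\big([a^z]\,\un e+\un R\,[b^z]\big)+O(\ep)V_\pm,\\
-\psi[F^\alpha]&=([a^z]-q)\big(\un A^\alpha\un e+O(\ep)\big).
\end{align*}
The jump $[a^z]$ cancels from \eqref{alg} at leading order. Put $X=(q,[b])$ and substitute $b_-=b_+-[b]$. Then \eqref{alg} becomes
\begin{equation}\label{alg2}
(\mathsf M+\ep\mathsf M')X+\ep\,\mathsf M''(a_+,a_-,b_+)=(\delta_0^\alpha\,\tilde g)_\alpha ,
\end{equation}
where $\mathsf M'$ and $\mathsf M''$ are $O(1)$ matrices and
\[
(\mathsf MX)^\alpha=\un R\,\un\Lambda\,[b^\alpha]-\un A^\alpha\big(q\,\un e+\un R\,[b^z]\big).
\]

The map $\mathsf M$ is onto. Indeed, let vectors $Y^0,\dots,Y^{d-1}$ be given. By \eqref{indep} there is a vector $p$ with $(\un A^\alpha\un e)\cdot p=-\un e\cdot Y^\alpha$ for every $\alpha$. Choose $q$ and $[b^z]$ so that $q\,\un e+\un R[b^z]=p$. Since $\un A^\alpha$ is symmetric, $Y^\alpha+\un A^\alpha p$ is orthogonal to $\un e$. It therefore equals $\un R\,\un\Lambda[b^\alpha]$ for some $[b^\alpha]$.

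The matrix $\mathsf M$ depends continuously on the point of the compact set $\Omega$. For small $\ep$, the matrix $\mathsf M_\ep=\mathsf M+\ep\mathsf M'$ thus has the bounded right inverse $\mathsf M_\ep^\dagger=\mathsf M_\ep^T(\mathsf M_\ep\mathsf M_\ep^T)^{-1}$. Condition \eqref{alg2} holds if
\begin{equation}\label{gauge}
(q,[b])=\mathsf M_\ep^\dagger\Big((\delta_0^\alpha\,\tilde g)_\alpha-\ep\,\mathsf M''(a_+,a_-,b_+)\Big).
\end{equation}
The $[b]$-rows of \eqref{gauge} are a transmission condition of the form \eqref{trans} with $\cB=O(1)$.

We solve \eqref{poteq} with this transmission condition by Theorem \ref{cells}. We then define $q$ by the remaining row of \eqref{gauge}, $\psi$ by \eqref{psi}, and $w=\pd_\nu V^\nu$. This solves \eqref{linprob}. All coefficients in the construction are smooth functions of $\su$ and its first two derivatives, and these functions have derivatives $\lesssim1$. The $C^k$ norms of the coefficients are therefore $\lesssim1+|\su|_{k+2}$, and \eqref{tame} follows from \eqref{tameV}.
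\end{proof}

\begin{remark}
Each hypothesis has a separate role. Because the mode is the fastest one (A1), all components of $b$ cross the fronts in the same direction, so one weight $e^{-Kz}$ controls them all. Genuine nonlinearity (A2) makes the fronts absorb $a$. Convexity (A3) makes $\mathsf M$ onto.
\end{remark}

\section{From approximate to exact shock trains\label{sec:exact}}

\begin{proposition}\label{shadow}
Let $\su^a$ be an approximate family whose residual is flat. For small $\ep$ there is a flat, negligible $\su'$ such that $\su^a+\su'$ is exact on $[0,T]$.
\end{proposition}

\begin{proof}
Let $\mathfrak B$ be the set of flat $\su'$ with $|\su'|_l\le\ep^3$. For $\su'\in\mathfrak B$, the train $\su=\su^a+\su'$ is regular with uniform constants, and $\cN(\su)$ is flat. Solve \eqref{linprob} with $(f,g)=-\cN(\su)$, and put $\sh=(w+\zeta\pd_zv,\psi)$. By Lemma \ref{lin},
\[
\cN(\su)+\cN'(\su)\sh=\big(\pd_z(\zeta E),\,[\zeta E]\big).
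\]
Since $\cN$ is a first-order operator, $|\cN(\su)|_k\lesssim1+|\su'|_{k+1}$. After increasing $l$, estimate \eqref{tame} and Taylor's formula give
\begin{gather}
|\cN(\su)|_k+|\sh|_k\lesssim1+|\su'|_{k+l},\qquad |\sh|_0\lesssim|\cN(\su)|_l,\label{N1}\\
|\cN(\su+\sh')|_0\lesssim|\sh'-\sh|_1+|\sh'|_1^2+|\sh|_1\,|\cN(\su)|_1
\qquad\text{if }\su'+\sh'\in\mathfrak B.\label{N2}
\end{gather}
The Appendix shows that under these bounds a smoothed Newton iteration converges to the required $\su'$.
\end{proof}

It remains to make the residual flat.

\begin{lemma}\label{prep}
Let $\su^a$ be an approximate family. (a) There is a negligible correction of $\su^a$ after which the residual is flat. (b) If compatible data differ negligibly from $\su^a|_{t=0}$, the corrected train can be chosen to attain them.
\end{lemma}

\begin{proof}
We use the following form of Borel's lemma. Let $\tau$ be the distance from one of the faces $t=0$, $z=0$, $z=\ep$, and let $f_0,f_1,\dots$ be negligible functions on that face. Then some negligible function has the Taylor series $\sum_i f_i\tau^i$. To see this, take a cutoff $\chi$ that equals $1$ near $0$ and is supported in $(-\frac12,\frac12)$, and form $\sum_if_i\tau^i\chi(L_i\tau/\ep)$. Here $L_0=1$, and $L_i$ is the least positive integer for which the $i$th term has $C^{i-1}$ norm at most $2^{-i}\ep^i$. For fixed $i$ we have $L_i=1$ once $\ep$ is small. Each term is therefore negligible, and so is the sum.

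(a) Keep $\varphi$ and $v_+$ fixed. The derivative of $J$ with respect to $v_-$ is $-\cA^z_-$, whose inverse is $O(1/\ep)$ by Lemma \ref{lax}. By the implicit function theorem, a negligible change of $v_-$ makes $J=0$.

On the faces $z=0$ and $z=\ep$ we have $(\cA^z)^{-1}=O(1/\ep)$. The equation $E=0$ thus determines the Taylor series of $v$ in $z$ recursively from the trace. Each step of the recursion is a smooth operation with bounds $\lesssim1$, and $\su^a$ satisfies the recursion up to negligible errors. The new Taylor coefficients therefore differ negligibly from the old ones. After a negligible correction, $J=0$ and $E$ vanishes to infinite order on both faces.

In the same way, since $\cA^0>0$, the equation $E=0$ determines the Taylor series of $v$ in $t$ from $v|_{t=0}$. The corrections to the coefficients are negligible. By induction they vanish to infinite order at $z=0$ and $z=\ep$, because $E$ does. Realizing them makes $E$ flat and leaves $J=0$.

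(b) By (R3) and $A^0>0$, we have $|[F^0]|\ge c\ep$. The equation $[F^0]\cdot J=0$ can therefore be solved for $\pd_t\varphi$, and then $E=0$ for $\pd_tv$, with bounds $\lesssim1$. These relations determine the Taylor series in $t$ of any train with flat residual from its data. For the given compatible data, that series differs negligibly, term by term, from the series of $\su^a$. Borel's lemma gives the correction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Negligible corrections of an approximate family are approximate. Lemma \ref{wkbtrain}, Lemma \ref{prep}(a) and Proposition \ref{shadow} therefore give the exact trains, and Lemma \ref{lax} shows that their fronts are admissible. These fronts lie within $O(\ep^2)$ of the surfaces $S=\ep\Theta_j$. At each time, the regions between corresponding surfaces have total volume $O(\ep)$. The function in \eqref{Lp} is $O(\ep)$ there and $O(\ep^2)$ elsewhere. This proves (a).

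Suppose that (b) fails for some $k$. For every $k'$, choose a value $\ep\le1/k'$ and compatible data for which it fails. Along a subsequence these data form a family that differs negligibly from $\su_{\rm WKB}^\ep|_{t=0}$. By Lemma \ref{prep}(b) and Proposition \ref{shadow}, they are attained for small $\ep$ by exact trains that differ negligibly from $\su_{\rm WKB}^\ep$. This is a contradiction.
\end{proof}

\section{Example: broken sound waves and the mean flow\label{sec:ex}}

We now return to the problem considered by Burby and Ruiz, for a general pressure law. We first check the hypotheses of Theorem \ref{main}, and then average the solutions it provides.

\subsection{The acoustic mode of a barotropic fluid}

With momentum density $\bm p=\rho\bm u$, the barotropic Euler equations are
\begin{equation}\label{euler}
\pd_t\rho+\nabla\cdot\bm p=0,\qquad
\pd_t\bm p+\nabla\cdot\Big(\frac{\bm p\otimes\bm p}{\rho}\Big)+\nabla P(\rho)=0 .
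\end{equation}
We assume that $c^2=P'(\rho)>0$ and $\cG=1+\rho c'(\rho)/c>0$. An isothermal fluid has $\cG=1$, and shallow water has $\cG=3/2$. The entropy variables are $v=(h-|\bm u|^2/2,\ \bm u)$, where $h'(\rho)=c^2/\rho$. The potentials $\cP^\mu$ are $(P,P\bm u)$.

Below, $\rho>0$, $\bm u$, $c$ and $\cG$ refer to an arbitrary smooth background solution. Let $S$ be a smooth function satisfying (A4), $\nabla S\neq0$ and
\begin{equation}\label{eik}
\pd_tS+\bm u\cdot\nabla S+c|\nabla S|=0 .
\end{equation}
Put $\bm e=\nabla S/|\nabla S|$, $\bm v_g=\bm u+c\bm e$ and $\Pi=\bm e\otimes\bm e+(\cG-1)\mathbb I$.

\begin{lemma}\label{sound}
These data define an acoustic triple. With $\sigma=\sqrt{2\rho}\,c\varrho$, the perturbation $\sigma r$ corresponds to $(\dot\rho,\dot{\bm u})=(\rho\varrho,\,c\varrho\bm e)$. Moreover,
\[
\cX=\pd_t+\bm v_g\cdot\nabla,\qquad
\Gamma\sigma=\cG c|\nabla S|\varrho,\qquad
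2\beta=\nabla\cdot\bm v_g-\cX\log(c|\nabla S|).
\]
\end{lemma}

\begin{proof}
For a perturbation $\dot v$, with $\dot h=c^2\dot\rho/\rho$, direct calculation gives
\[
\dot v\cdot\un A(\xi)\dot v=\rho\,(\xi_0+\bm u\cdot\bm\xi)\big(\dot h^2/c^2+|\dot{\bm u}|^2\big)+2\rho\,\dot h\,\bm\xi\cdot\dot{\bm u}.
\]
For $\xi=\kappa$ this equals $-\rho c|\nabla S|\,|\dot{\bm u}-\dot h\bm e/c|^2$. This proves (A1) and gives $r$ and $\cX$. If $\un A(\xi)r=0$, the $\dot{\bm u}$-component gives $(\xi_0+\bm u\cdot\bm\xi)\bm e+c\bm\xi=0$, which proves (A3). The number $\Gamma$ is the derivative of the speed $\bm u\cdot\nabla S+c|\nabla S|$ with respect to the state in the direction $r$. This gives the formula for $\Gamma\sigma$, and hence (A2).

By the symmetry of $\pd_v^3\cP^\mu$,
\[
2\beta=\nabla\cdot\bm v_g+\pd_\mu\un v\cdot\pd_v^2F^\mu(r,r).
\]
Since $\un A^\mu\pd_\mu\un v=0$, the second derivative here may be taken along any curve of states tangent to $r$. Along a straight line in $(\rho,\bm p)$, only the momentum flux has a nonzero second derivative. In the direction $\sigma r$ it is
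\begin{equation}\label{second}
2\rho\,\dot{\bm u}\otimes\dot{\bm u}+P''\dot\rho^2\,\mathbb I=\sigma^2\,\Pi .
\end{equation}
Hence $2\beta=\nabla\cdot\bm v_g+\Pi:\nabla\bm u$. Differentiating \eqref{eik} gives
\begin{equation}\label{ray}
\cX\,\pd_iS=-\pd_jS\,\pd_iu_j-|\nabla S|\,\pd_ic ,
\end{equation}
and the continuity equation gives $\cX\log c=\bm e\cdot\nabla c-(\cG-1)\nabla\cdot\bm u$. Together these yield $\cX\log(c|\nabla S|)=-\Pi:\nabla\bm u$.
\end{proof}

\subsection{Wave action and circulation after breaking}

Let $\sigma$ be a shock profile, and let $(\rho^\ep,\bm p^\ep)$ be the exact solutions from Theorem \ref{main}(a). Let $(\bar\rho,\bar{\bm p})$ be the $\theta$-averages of the density and momentum of the summed profile $U$ from Lemma \ref{wkbtrain}. These are smooth, and they differ from the background by $O(\ep^2)$ in every $C^k$. Define the wave action density and its dissipation rate by
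\begin{equation}
\cI=\frac{\rho c}{|\nabla S|}\,\langle\varrho^2\rangle,\qquad
\cD=\frac{\cG\rho c^2}{6}\sum_{j=1}^m\big|[\varrho]_j\big|^3>0 .
\end{equation}

\begin{theorem}[Wave--mean-flow equations after breaking]\label{wmf}
For each smooth function $\phi$ on $\TT^d$ and each $M$, the integrals of $\phi\,(\rho^\ep-\bar\rho)$ and $\phi\,(\bm p^\ep-\bar{\bm p})$ are $O(\ep^M)$, uniformly on $[0,T]$. Moreover, in every $C^k$,
\begin{gather}
\pd_t\bar\rho+\nabla\cdot\bar{\bm p}=O(\ep^M),\label{w1}\\
\pd_t\bar{\bm p}+\nabla\cdot\Big(\frac{\bar{\bm p}\otimes\bar{\bm p}}{\bar\rho}+P(\bar\rho)\,\mathbb I+\ep^2c|\nabla S|\,\cI\,\Pi\Big)=O(\ep^3),\label{w2}\\
\pd_t\cI+\nabla\cdot(\bm v_g\cI)=-\cD .\label{w3}
\end{gather}
\end{theorem}

\begin{proof}
By Theorem \ref{main}, we may replace the exact solution by $U(x,S/\ep)$ in the integrals. Let $G$ be a profile with zero mean. Its primitive $G_1$ with zero mean is a continuous profile. With $Y=|\nabla S|^{-2}\nabla S\cdot\nabla$,
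\[
G(x,S/\ep)=\ep\,Y\big(G_1(x,S/\ep)\big)-\ep\,(YG_1)(x,S/\ep).
\]
Multiply by $\phi$ and integrate by parts. Both resulting integrals again involve profiles with zero mean, and both carry a factor $\ep$. Iterating proves the first claim.

By \eqref{mean} and \eqref{ext}, $\pd_\mu\langle F^\mu(U)\rangle$ is negligible. The mass component is \eqref{w1}. In the momentum component, expand the flux about $(\bar\rho,\bar{\bm p})$. The linear term has zero mean. By \eqref{second}, the quadratic term has mean $\frac12\ep^2\langle\sigma^2\rangle\Pi+O(\ep^3)$. Since $\frac12\langle\sigma^2\rangle=c|\nabla S|\cI$, this is \eqref{w2}.

Finally, multiply \eqref{burgers} by $\sigma$ on each $D_j$, integrate in $\theta$, and use the jump conditions. This gives
\[
(\cX+2\beta)\,\tfrac12\langle\sigma^2\rangle=\frac\Gamma{12}\sum_{j=1}^m[\sigma]_j^3 .
\]
By Lemma \ref{sound}, this is \eqref{w3} multiplied by $c|\nabla S|$.
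\end{proof}

\begin{corollary}[Generation of mean circulation]\label{circ}
If the closed curve $C(t)$ moves with the velocity $\bar{\bm u}=\bar{\bm p}/\bar\rho$, then
\begin{equation}\label{kelvin}
\frac d{dt}\oint_{C(t)}\Big(\bar{\bm u}-\ep^2\frac{\cI}{\rho}\nabla S\Big)\cdot d\bm x
=\ep^2\oint_{C(t)}\frac{\cD}{\rho}\,\nabla S\cdot d\bm x+O(\ep^3).
\end{equation}
\end{corollary}

\begin{proof}
Put $\mathsf T=c|\nabla S|\cI\,\Pi$, and let $\mathfrak L$ denote the Lie derivative. By \eqref{w1} and \eqref{w2}, modulo exact forms,
\[
(\pd_t+\mathfrak L_{\bar{\bm u}})(\bar{\bm u}\cdot d\bm x)=-\ep^2\rho^{-1}(\nabla\cdot\mathsf T)\cdot d\bm x+O(\ep^3).
\]
By \eqref{w3}, \eqref{ray} and the continuity equation,
\begin{align*}
\rho\,(\pd_t+\mathfrak L_{\bm u})\Big(\frac\cI\rho\nabla S\cdot d\bm x\Big)
&=-\Big(\cD\nabla S+\cI|\nabla S|\nabla c+\nabla\cdot\big(c|\nabla S|\cI\,\bm e\otimes\bm e\big)\Big)\cdot d\bm x\\
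&=-\Big(\cD\nabla S+\nabla\cdot\mathsf T-\rho\nabla\big(c'\cI|\nabla S|\big)\Big)\cdot d\bm x .
\end{align*}
Subtract $\ep^2/\rho$ times the second identity from the first, use $\bar{\bm u}=\bm u+O(\ep^2)$, and integrate over $C(t)$.
\end{proof}

\begin{remark}
With $\cD=0$, $\cG=1$ and $c=1$, equations \eqref{eik} and \eqref{w1}--\eqref{kelvin} agree, to the order shown, with the wave--mean-flow model and the mean circulation theorem of Ref.~\onlinecite{BR}. The right side of \eqref{kelvin} is the pseudomomentum rule for breaking waves, obtained formally by B\"uhler.\cite{Buhler} Here it is a statement about exact solutions of \eqref{euler}. For the sawtooth of Remark \ref{saw}, $\langle\varrho^2\rangle=[\varrho]^2/12$, and the equations close with
\[
\cD=4\sqrt3\,\cG\,(c/\rho)^{1/2}\,\big(|\nabla S|\,\cI\big)^{3/2}.
\]
\end{remark}

\section{Discussion\label{sec:disc}}

We have shown three things. (i) The linearized equations for a train of $O(1/\ep)$ weak acoustic shocks can be solved on any fixed time interval with only polynomial losses in $\ep$. (ii) Nonlinear WKB series with shock profiles are therefore asymptotic to exact entropy solutions, in any dimension and on any smooth background. (iii) For barotropic flow, these solutions lose wave action and generate mean circulation at explicit rates.

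Several ingredients come from earlier work. Integrated variables and weights for the transverse modes are standard for one-dimensional viscous shocks.\cite{MN,Goodman} The role of convexity for a single weak front was identified by M\'etivier,\cite{Metivier} and conormal estimates with a Nash--Moser iteration were used for such a front in Ref.~\onlinecite{FM}. Correcting a highly accurate approximate solution is the strategy of Gu\`es.\cite{Gues} The formula for $\beta$ in Lemma \ref{sound} is the classical conservation of linear wave action.\cite{BG} To our knowledge, the potential \eqref{poteq} and the reduction to \eqref{gauge} are new. They give an estimate that survives when the number of fronts grows.

The theorem concerns shocks that have already formed and that remain separated. It does not follow a smooth wave through the instant of breaking, and it does not cover the merging of shocks, caustics, or the crossing of two trains. The perturbations in Theorem \ref{main}(b) must be compatible and of size a high power of $\ep$. We make no claim of uniqueness among general weak solutions. The natural next problem is to join the present result to the smooth theory across the breaking time.

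\appendix
\section{Convergence of the iteration}

We complete the proof of Proposition \ref{shadow}. The scheme is a Nash--Moser iteration with an approximate right inverse,\cite{Zehnder,SR} in which we keep track of the powers of $\ep$.

Put $k_*=2l(2l+11)$. Given a flat $\sh$, extend it by zero to $t<0$, and extend it across the faces in $z$ by Seeley's operator.\cite{Seeley} Convolve at scale $1/\tau$ with a smooth kernel that is compactly supported in $t>0$, has integral one, and has vanishing moments of orders $1$ to $k_*$. The result $\mathcal S_\tau\sh$ is flat, and for $\tau\ge1$,
\[
|\mathcal S_\tau\sh|_k\lesssim|\sh|_k,\qquad
|\mathcal S_\tau\sh|_{k+l}\lesssim\tau^l|\sh|_k,\qquad
|\sh-\mathcal S_\tau\sh|_1\lesssim\tau^{1-k_*}|\sh|_{k_*}.
\]
Let $K_k=\ep^{-M_k}\ge2$ be nondecreasing in $k$. Choose it to dominate the constants at order $k$ in these bounds, in \eqref{N1}--\eqref{N2}, and in the interpolation inequalities. Put $\tau_i=\ep^{-p(3/2)^i}$, with $p\ge1$ so large that $K_{k_*}^{3i+1}\le\tau_i^{1/10}$ for all $i\ge0$. Define
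\[
\su'_0=0,\qquad \su'_{i+1}=\su_i'+\mathcal S_{\tau_i}\sh_i,
\]
where $\sh_i$ is the step $\sh$ computed at $\su_i=\su^a+\su_i'$.

We claim that $\su_i'\in\mathfrak B$ and $|\cN(\su_i)|_0\le\tau_i^{-10}$ for all $i$. For $i=0$ this holds for small $\ep$, because $\cN(\su^a)$ is negligible. Assume it holds up to $i$. By \eqref{N1}, step $i'$ multiplies $1+|\su'|_{k+l}$ by at most $K_k^3\tau_{i'}^l$. Since $\prod_{i'<i}\tau_{i'}\le\tau_i^2$, we have for every $k$
\begin{equation}\label{high}
|\cN(\su_i)|_k+|\sh_i|_k\le K_k^{3i+1}\tau_i^{2l}.
\end{equation}
By interpolation and the choice of $k_*$, if $|f|_0\le\tau_i^{-a}$ with $0\le a\le10$ and $|f|_{k_*}\le\tau_i^{2l+1}$, then $|f|_l\le\tau_i^{-a+0.6}$. Using this with \eqref{N1} and \eqref{high}, we obtain in turn
\[
|\cN(\su_i)|_l\le\tau_i^{-9.4},\qquad
|\sh_i|_0\le\tau_i^{-9.3},\qquad
|\sh_i|_l\le\tau_i^{-8.7},\qquad
|\mathcal S_{\tau_i}\sh_i|_l\le\tau_i^{-8.6}.
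\]
The same bounds hold at the earlier steps, and $\sum_i\tau_i^{-8.6}\le\ep^3$. Hence $\su'_{i+1}\in\mathfrak B$. Also $|\sh_i-\mathcal S_{\tau_i}\sh_i|_1\le\tau_i^{-17}$, by \eqref{high}. Then \eqref{N2} gives
\[
|\cN(\su_{i+1})|_0\le3\tau_i^{-16.9}\le\tau_i^{-15}=\tau_{i+1}^{-10},
\]
which proves the claim.

For any $k\ge1$, interpolate between $|\sh_i|_0\le\tau_i^{-9.3}$ and \eqref{high} at order $k'=2k(2l+11)$. This gives
\begin{equation}\label{tail}
|\mathcal S_{\tau_i}\sh_i|_k\le K_{k'}^{3i+3}\,\tau_i^{-8}.
\end{equation}
The right side is summable in $i$. Thus $\su_i'$ converges in every $C^k$ to a flat $\su'$ with $\cN(\su^a+\su')=0$.

Finally, each fixed $\su_i'$ is negligible, by induction. Indeed, if $\su_i'$ is negligible, then so is $\cN(\su_i)$, and so is $\sh_i$ by \eqref{N1}, \eqref{high} and interpolation. Given $k$ and $M$, estimate \eqref{tail} provides an $i$ with $|\su'-\su'_i|_k=O(\ep^M)$. Hence $\su'$ is negligible.\qed

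\end{document}
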